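\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ent}{\mathbf H}
\newcommand{\Inf}{\mathbf I}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal O}
\newcommand{\Pl}{\mathcal P}
\newcommand{\Kb}{\overline K}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\g}{\mathfrak g}
\newcommand{\ff}{\mathfrak f}
\newcommand{\sub}{\subseteq}
\newcommand{\eps}{\varepsilon}

\title{Word balls and generic elements of anisotropic linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

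\begin{document}

\begin{abstract}
Let $\Gamma$ be a dense subgroup of a compact connected simple Lie group $G$, with the word metric of an arbitrary finite generating set. We prove that a proper algebraic subset of $G$ contains an exponentially small proportion of the ball of radius $n$, and we deduce that almost every element of the ball topologically generates a Cartan subgroup of $G$. The matrix entries may be transcendental, and the same results hold for anisotropic simple groups over any field of characteristic $0$. The proof rests on an entropy inequality. It also shows that a finitely generated linear group in characteristic $0$ without nontrivial unipotent elements is either virtually abelian or statistically hyperbolic for all its finite generating sets.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a group generated by a finite symmetric set $S$, and let $B_n$ be the ball of radius $n$ in the word metric. A set $X\sub\Gamma$ is called \emph{exponentially negligible} if $|X\cap B_n|/|B_n|$ tends to $0$ exponentially fast. If $\Gamma$ is Zariski dense in a simple algebraic group, one expects every proper algebraic subset to be exponentially negligible, whatever $S$ is.

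Questions of this kind are well understood in two situations. The first is that of random walks, where one counts words instead of elements and the letters are independent \cite{Ao,LM}. The second is that of groups with some negative curvature, where geodesics can be controlled \cite{GTT,HY}. For balls in general linear groups, the closest result known to us is that of Breuillard, Cornulier, Lubotzky and Meiri \cite{BCLM}: if $\Gamma$ is not virtually solvable, then the elements of $B_n$ have exponentially many characteristic polynomials. To our knowledge the expectation above is open in the literature, even for the set of non-regular elements and for subgroups of compact Lie groups.

A related problem concerns pairs of points. Following Duchin, Leli\`evre and Mooney \cite{DLM}, $(\Gamma,S)$ is \emph{statistically hyperbolic} if the average distance between two points of the sphere of radius $n$ is $(2-o(1))n$. This holds for non-elementary hyperbolic and relatively hyperbolic groups \cite{DLM,OY}, and the authors of \cite{DLM} point out that they know no group of exponential growth for which it fails. For groups of exponential growth it is also an easy consequence of the property of rapid decay. That property is conjectured by Valette for cocompact lattices, for which a weaker decay estimate has recently been obtained in \cite{DR}.

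We settle both problems for \emph{anisotropic groups over an arbitrary field of characteristic $0$}, and so for compact Lie groups. The finitely generated subgroups of the latter form a large class, which contains all the virtually special groups \cite{Ag}. In general nothing is known about their geodesics, and when the entries are transcendental there is no evident locally compact algebraic group in which they are discrete. We use only that a subword of a short word is short. This forces consecutive blocks of a typical word to be almost independent.

In \S3 we show that a product $xgw$, with $g$ short and generic in an algebraic group containing $x$ and $w$, almost determines $x$ (Proposition \ref{decode}). We also show that the Poincar\'e series of a proper reductive subgroup converges at the growth rate of $\Gamma$ (Proposition \ref{poincare}). Inserting a generic element between two factors is a device of Abels, Margulis and Soifer \cite{AMS} and of Quint \cite{Q}. The use of many complex embeddings of a finitely generated field goes back to \cite{GHW}.

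In \S4 we remove the generic element. If $x\in B_n$ has almost maximal entropy given $w$, then $xw$ almost determines $x$ (Theorem \ref{entropy}). The statement is in the spirit of Kaimanovich's entropy criteria \cite{Ka}, and the proof uses a version of the weak general position of \cite{BDZ}. It follows that a finitely generated linear group in characteristic $0$, without nontrivial unipotents and not virtually abelian, is statistically hyperbolic for every $S$ (Corollary \ref{stat}).

Finally, in \S5 we prove that proper algebraic subsets of an anisotropic simple group are exponentially negligible, with a bound linear in the degree (Theorem \ref{main}). As in \cite{DOP}, the contradiction comes from a divergent Poincar\'e series. We deduce that almost every element of $B_n$ generates a dense subgroup of a Cartan subgroup, and that almost every pair generates a dense subgroup of the whole group (Corollary \ref{cartan}). The existence of elements of the first kind is due to Prasad and Rapinchuk \cite{PR}. We do not treat isotropic groups such as $\SL_d(\Z)$ (see Remark \ref{limits}).

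\section{Basic notions}

Throughout, $K$ is a finitely generated field of characteristic $0$ and $\Gamma\leq\SL_d(K)$ is generated by a finite symmetric set $S$ containing $1$. Every finitely generated linear group in characteristic $0$ has this form. We write $|\gamma|$ for the word length, $B_n=S^n$, $\sigma=\log|S|$ and $h=\lim\frac1n\log|B_n|$, and we assume $h>0$. By submultiplicativity,
$$hn\leq\log|B_n|\leq hn+o(n).$$

\emph{Algebraic sets.} A \emph{subvariety} is an irreducible closed subset of $\SL_d(\Kb)$, and a \emph{polynomial} on it is a polynomial in the matrix entries. Translations preserve degrees. We use B\'ezout's inequality, and the fact that a subvariety of degree at most $\Delta$ is the zero set of polynomials of degree at most $\Delta$ \cite{He}.

\medskip
\emph{Entropy.} We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information, and apply them only to random variables with finitely many values. If $x$ takes values in a finite set $B$, and the sets $Z_w\sub B$ satisfy $|Z_w|\leq e^{-\tau}|B|$, then
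\begin{equation}\label{E1}
\Ent(x\mid w)\leq\log|B|+\log2-\tau\,\PP(x\in Z_w).
\end{equation}
If $w_1,\dots,w_m$ are conditionally independent given $x$, then
\begin{equation}\label{E2}
\Inf(x;w_1,\dots,w_m)\leq\textstyle\sum_i\Inf(x;w_i).
\end{equation}

Let $x$ be a random element of $B_n$ and $w$ a random point of a $\Gamma$-set. Write $x=x_1\cdots x_n$, where the $x_i\in S$ are functions of $x$, and put $x_i=1$ for $i>n$. Let $p$ be uniform in $\{0,\dots,n-1\}$ and independent of $(x,w)$. We define the \emph{tails} and the \emph{blocks}
$$z_i:=x_{i+1}\cdots x_nw,\qquad y_L:=x_{p+1}\cdots x_{p+L},$$
so that $z_p=y_Lz_{p+L}$. Replacing $p$ by $p+i$ changes any probability by at most $i/n$.

\begin{lem}\label{blocks}
For every $L\leq n$,

$(1)$ $\Ent(y_L\mid z_{p+L})\geq\frac Ln\big(\Ent(x\mid w)-\sigma L\big)$, and

$(2)$ $\Ent(y_L\mid z_p)\geq\frac Ln\big(\Ent(x\mid xw)-\sigma L\big)$.
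\end{lem}
\begin{proof}
Put $b_i=x_{i+1}\cdots x_{i+L}$ and fix $0\leq r<L$. Then $x$ is the product of $x_1\cdots x_r$ and of the $b_i$ with $i\equiv r \pmod L$, $0\leq i<n$. The later factors and $w$ determine $z_{i+L}$, so the chain rule gives $\Ent(x\mid w)\leq\sigma L+\sum_{i\equiv r}\Ent(b_i\mid z_{i+L})$. Summing over $r$ gives (1) with $p$ added to the conditioning, which is stronger. For (2), use that the earlier factors and $xw$ determine $z_i$.
\end{proof}

\emph{Absolute values.} The field $K$ is finite over some $K_0=\Q(X_1,\dots,X_s)$. Fix a nonzero $f\in\Z[X]$ such that the entries of $S$ are integral over $R:=\Z[X][1/f]$, and let $\widetilde R$ be the integral closure of $R$ in $K$. The \emph{size} of a nonzero $P\in\Z[X]$ is $2+\deg P+\log\|P\|$, where $\|P\|$ is the largest modulus of a coefficient.

\begin{lem}\label{zeta}
There are $\zeta\in\mathbb C^s$ and $C$ such that $|P(\zeta)|\geq\exp(-m^C)$ for every nonzero $P\in\Z[X]$ of size at most $m$.
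\end{lem}
\begin{proof}
Take $\zeta$ at random in the unit polydisc, and let $0<\eta<1$. Factor $P$ in the last variable and apply induction to its leading coefficient. We get $|P(\zeta)|\geq\eta^{sm}$ outside an event of probability $sm\eta^2$. There are $\exp(O(m^{s+1}))$ polynomials of size at most $m$. Now take $\eta=\exp(-m^{s+2})$ and apply the Borel--Cantelli lemma.
\end{proof}

Each $j\in\Z^s$ gives an archimedean absolute value $|\beta|_j=|\beta(\zeta+j)|$ on $K_0$. Let $\Pl$ be the finite set formed by the absolute values $e^{\deg\beta}$ and $e^{-\mathrm{ord}_\pi\beta}$, where $\pi$ runs over the irreducible factors of $f$ in $\Z[X]$. We write $[N]=\Z\cap[1,N]$.

\begin{lem}\label{count}
Let $D\geq1$ and $N\geq2D(1+\deg f)$ be integers, and let $J\sub[N]^s$ satisfy $|J|>N^s/2$. Then at most $\exp(N^{O(1)})$ elements $\beta\in R$ satisfy $|\beta|_v\leq e^D$ for all $v\in\Pl\cup J$.
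\end{lem}
\begin{proof}
The bounds at $\Pl$ show that $P:=f^D\beta$ lies in $\Z[X]$ and has degree at most $N/2$. By the Schwartz--Zippel lemma, evaluation on $J$ is injective on the complex polynomials of degree at most $N/2$. Its matrix has integer entries, and the values of $P(\zeta+X)$ on $J$ are at most $\exp(N^{O(1)})$. Cramer's rule therefore bounds the coefficients of $P(\zeta+X)$, and hence those of $P$, by $\exp(N^{O(1)})$.
\end{proof}

For each $v\in\Pl\cup\Z^s$ we fix at most $[K:K_0]$ extensions of $v$ to $\Kb$ which induce all its extensions to $K$. We call them the \emph{places above} $v$. If $\alpha\in\widetilde R$ is bounded by $e^D$ at these places, then its minimal polynomial over $K_0$ has coefficients in $R$ bounded by $e^{O(D)}$ at $v$.

\medskip
\emph{Ultraproducts.} We often consider sequences indexed by $\nu\in\mathbb N$, and usually omit the index. Limits in $\nu$, and the words ``almost all'', refer to a fixed nonprincipal ultrafilter. A \emph{scale} is a sequence of integers $q=q_\nu\to\infty$. A real sequence is \emph{moderate} if, for some $C$, it is at most $q^C$ for almost all $\nu$.

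\begin{rem}\label{unif}
Let $\varphi_\nu$ be real functions on nonempty sets. If $\varphi_\nu(a_\nu)$ is moderate for every sequence $(a_\nu)$, then $\sup\varphi_\nu$ is moderate. Indeed, choose $a_\nu$ with $\varphi_\nu(a_\nu)\geq\min(\sup\varphi_\nu-1,q^\nu)$.
\end{rem}

Let $\Omega$ be the ultrapower of $\Kb$. The sequences of fractions whose numerators and denominators have moderate size form, together with $0$, a subfield of $\Omega$. We denote its algebraic closure in $\Omega$ by $\kk$. It contains $\Kb$. It also contains the entries of any sequence of elements of $B_q$, because their coordinates in a basis of $K$ over $K_0$ are fractions of polynomials of size $O(q)$.

A place is \emph{admissible} (for the index $\nu$) if it lies above $\Pl\cup[e^q]^s$. A sequence $v$ of admissible places defines a valuation ring of $\Omega$,
$$\OO_v:=\{\alpha\in\Omega:\log|\alpha|_v\text{ is moderate}\}.$$
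Translation by $j\in[e^q]^s$ multiplies sizes by $O(q)$. Thus Lemma \ref{zeta}, and the fact that $\OO_v$ is integrally closed, give $\kk\sub\OO_v$.

\begin{rem}\label{grid}
Apply Lemma \ref{count} to minimal polynomials. For every $C$ we get a moderate sequence of integers $N$ with the following property. If $J\sub[N]^s$ and $|J|>N^s/2$, then at most $\exp(q^{O(1)})$ elements of $\widetilde R$ are bounded by $\exp(q^C)$ at all the places above $\Pl\cup J$. These places are admissible for almost all $\nu$.
\end{rem}

\section{Generic products}

The aim of this section is to recover a factor from a product. We first do so over a valued field. We then apply the result at many places simultaneously and count with Remark \ref{grid}.

The norm of a matrix is always the largest absolute value of its entries. For a valuation of $\Omega$ which is trivial on $\kk$, written multiplicatively, it does not depend on the choice of a $\kk$-basis. The next lemma is classical for real valuations \cite[\S4.4]{BT}. We include a proof because our valuations have higher rank.

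\begin{lem}\label{valued}
Let $\OO\supseteq\kk$ be a valuation ring of $\Omega$. Let $M$ be a connected reductive $\kk$-group, with opposite Borel subgroups $TU$ and $TU^-$.

$(1)$ Every $z\in M(\Omega)$ lies in $M(\OO)cM(\OO)$ for some $c\in T(\Omega)$ with $|\alpha(c)|\geq1$ for all positive roots $\alpha$. Hence $\|\rho(z)\|=|\lambda(c)|$ for every irreducible representation $\rho$ of highest weight $\lambda$.

$(2)$ Let $\rho_1,\dots,\rho_r$ be irreducible representations whose highest weights $\lambda_i$ span $X^*(T)\otimes\Q$, with $\lambda_1$ regular. Suppose that $z=xw=x'w'$ in $M(\Omega)$ and that, for all $i$,
$$\|\rho_i(z)\|=\|\rho_i(x)\|\,\|\rho_i(w)\|=\|\rho_i(x')\|\,\|\rho_i(w')\|,\qquad\|\rho_i(x)\|=\|\rho_i(x')\|.$$
Then $x^{-1}x'\in M(\OO)$.
\end{lem}
\begin{proof}
Let $\xi_i$ be a highest weight vector of $\rho_i$ over $\kk$, and $\xi_i^*$ the corresponding coordinate in a weight basis. As $\lambda_1$ is regular, $u\mapsto\rho_1(u)\xi_1$ is a closed embedding of $U^-$. Hence
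\begin{equation}\label{integral}
u\in U^-(\Omega)\text{ and }\|\rho_1(u)\xi_1\|\leq1\quad\text{imply}\quad u\in U^-(\OO).
\end{equation}

(1) By irreducibility, after multiplying $z$ on both sides by elements of $M(\kk)$ we may assume $|\xi_1^*(\rho_1(z)\xi_1)|=\|\rho_1(z)\|$. In particular $z$ lies in the big cell, say $z=ucu'\in U^-TU$, and $\|\rho_1(z)\|=|\lambda_1(c)|$. By \eqref{integral} and its dual, $u,u'\in M(\OO)$. Thus $\|\rho_1(c)\|=|\lambda_1(c)|$. Since $\lambda_1-\alpha$ is a weight of $\rho_1$ for each simple root $\alpha$, we get $|\alpha(c)|\geq1$.

(2) By (1) we may assume $z=c$. The flag variety is complete, so $w=\kappa ub$ with $\kappa\in M(\OO)$, $u\in U^-(\Omega)$ and $b\in T(\Omega)$. Then $x=cb^{-1}u^{-1}\kappa^{-1}$, and
$$\|\rho_i(x)\|\geq|\lambda_i(cb^{-1})|,\qquad\|\rho_i(w)\|\geq|\lambda_i(b)|\,\|\rho_i(u)\xi_i\|\geq|\lambda_i(b)|.$$
The product of the left sides is $|\lambda_i(c)|$, so all these are equalities. By \eqref{integral}, $x\in cb^{-1}M(\OO)$. Moreover, the values $|\lambda_i(cb^{-1})|=\|\rho_i(x)\|$ determine $cb^{-1}$ modulo $T(\OO)$. The same holds for $x'$.
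\end{proof}

\begin{definition}\label{generic}
Let $q$ be a scale and let $H_\nu\leq\SL_d(\Kb)$ be connected algebraic subgroups of bounded degree. Let $x,g,w$ be sequences of random elements of $H_\nu\cap\Gamma$, with $g\in B_q$. We say that $g$ is \emph{generic over} $(x,w)$ if $\PP(P_{x,w}(g)=0)\to0$ whenever the $P_{x,w}$ are polynomials of bounded degree, depending on $\nu$, $x$ and $w$, none of which vanishes identically on $H_\nu$.
\end{definition}

In this situation the ultraproduct $H$ of the $H_\nu$ is an algebraic subgroup of $\SL_d(\Omega)$. Genericity implies that $H$ is irreducible and that the ultraproduct of the sets $H_\nu\cap B_q$ is Zariski dense in it. In particular $H$ is defined over $\kk$. We represent each $\kk$-representation of $H$ by a sequence of representations of the $H_\nu$, given by polynomials of bounded degree, and denote both by the same letter.

\begin{rem}\label{exists}
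Let $H$ be a fixed connected group of positive dimension in which $H\cap\Gamma$ is dense. Then, for every scale, there are sets $A_\nu\sub H\cap B_q$ whose uniform random element is generic over any pair independent of it. Indeed, let $m$ be the dimension of the space of functions of degree at most $\Delta$ on $H$. By density we can choose successively $m\Delta$ points of $H\cap\Gamma$, any $m$ of which give independent linear forms on this space. A nonzero function of the space vanishes at fewer than $m$ of them. Now let $\Delta$ tend to infinity slowly with $\nu$.
\end{rem}

\begin{lem}\label{transversal}
Let $g$ be generic over $(x,w)$ and let $\rho$ be an irreducible $\kk$-representation of $H$. There is $C$ with the following property. For every sequence $v$ of admissible places, and all nonzero square matrices $Y,Y'$ over $\Kb$ of size $\dim\rho$ depending on $\nu$, $x$ and $w$,
$$\big|\log\|Y\rho(g)Y'\|_v-\log\|Y\|_v-\log\|Y'\|_v\big|\leq q^C$$
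holds with probability tending to $1$.
\end{lem}
\begin{proof}
For sequences in $H_\nu\cap B_q$ the entries of $\rho$ lie in $\kk\sub\OO_v$. So the upper bound on $\|Y\rho(g)Y'\|_v$ always holds, by Remark \ref{unif}.

Suppose that $g_1,\dots,g_m\in H_\nu\cap B_q$ and that the $\rho(g_i)$ form a basis of the matrix algebra. Along any such sequence, the coordinates of the elementary matrices $E_{ab}$ in this basis lie in $\kk$. By Remark \ref{unif} they are uniformly bounded by $\exp(q^{O(1)})$ at the admissible places. Since $\max_{a,b}\|YE_{ab}Y'\|_v=\|Y\|_v\|Y'\|_v$, some $g_i$ satisfies the lower bound, for a suitable uniform $C$.

Therefore the elements which violate the lower bound are mapped by $\rho$ into a hyperplane. By Burnside's theorem this hyperplane defines a polynomial of bounded degree which is nonzero on $H_\nu$. We conclude by genericity.
\end{proof}

\begin{prop}\label{decode}
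Suppose that $\Gamma$ has no nontrivial unipotent elements. Let $g$ be generic over $(x,w)$, with $|x|\leq e^q$. Then there is an event of probability tending to $1$ on which each value of $xgw$ is compatible with at most $\exp(q^{O(1)})$ values of $xg$.
\end{prop}
\begin{proof}
Let $M$ be the quotient of $H$ by its unipotent radical. Choose $\rho_1,\dots,\rho_r$ as in Lemma \ref{valued}, and view them as representations of $H$. Put $y=xg$. Call a place $v$ \emph{good} for $(y,w)$ if, for all $i$,
$$\big|\log\|\rho_i(yw)\|_v-\log\|\rho_i(y)\|_v-\log\|\rho_i(w)\|_v\big|\leq q^{C_1}.$$
By Lemma \ref{transversal} we can fix $C_1$ so that an admissible place is good with probability $1-o(1)$. This is uniform in the place, since we may choose the worst one for each $\nu$.

Write $\chi(t)$ for the characteristic polynomial of $t$. By density there are boundedly many $\gamma_l\in H_\nu\cap B_q$ such that a polynomial of degree at most $d$ vanishing at all of them vanishes on $H_\nu$. An element $t\in H_\nu\cap\Gamma$ is determined by the polynomials $\chi(\gamma_lt)$. Indeed, if $t'$ has the same ones, then $\chi(\gamma t)=\chi(\gamma t')$ for all $\gamma\in H_\nu$. Taking $\gamma=t^{-1}$ shows that $t^{-1}t'$ is unipotent, hence trivial.

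\emph{Claim.} There is $C_2$ with the following property. Suppose that $yw=y'w'$, that an admissible place $v$ is good for both pairs, and that $\log\|\rho_i(y)\|_v$ and $\log\|\rho_i(y')\|_v$ have the same integer part for all $i$. Then the coefficients of the $\chi(\gamma_ly^{-1}y')$ are bounded by $\exp(q^{C_2})$ at $v$.

Indeed, along any sequence of such data, Lemma \ref{valued}\,(2) shows that the image of $y^{-1}y'$ lies in $M(\OO_v)$. The coefficients of $t\mapsto\chi(\gamma_lt)$ are regular functions on $M$ defined over $\kk$, because the unipotent radical acts trivially on composition factors. Their values thus lie in $\OO_v$, and Remark \ref{unif} proves the claim.

Let $N$ be given by Remark \ref{grid} for $C_2$. Let $J$ be the set of $j\in[N]^s$ such that all the places above $j$ are good. Consider the event that $|J|>N^s/2$ and that all the places above $\Pl$ are good. By Markov's inequality its probability tends to $1$.

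On this event, define the \emph{type} of $(y,w)$ to be $J$ together with the integer parts of $\log\|\rho_i(y)\|_v$, for all $i$ and all $v$ above $\Pl\cup J$. Since $|y^{\pm1}|\leq e^q+q$, these integers have modulus $e^{O(q)}$. So there are $\exp(q^{O(1)})$ types. Fix one pair $(y,w)$, and let $(y',w')$ have the same type and the same product. The coefficients of the $\chi(\gamma_ly^{-1}y')$ lie in $\widetilde R$. By the claim and Remark \ref{grid} there are $\exp(q^{O(1)})$ possibilities for them, and hence for $y'$.
\end{proof}

\begin{cor}\label{growth}
If $\Gamma$ has no nontrivial unipotent elements, then there is $C$ such that $\log|B_n|\leq hn+(\log n)^C$ for all large $n$.
\end{cor}
\begin{proof}
Let $H$ be the identity component of the Zariski closure of $\Gamma$. Since $H\cap\Gamma$ has finite index, $|H\cap B_n|/|B_n|$ is bounded away from $0$. Take any sequence $n\to\infty$ and put $q=\lceil\log n\rceil$. Let $x,g,w$ be independent, with $x,w$ uniform in $H\cap B_n$ and $g$ as in Remark \ref{exists}. A triple is determined by $xgw$, $xg$ and $g$. So Proposition \ref{decode} gives
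$$\tfrac12|H\cap B_n|^2\leq\exp(q^{O(1)})\,|B_{2n+q}|.$$
Put $b(n)=\log|B_n|$. As the sequence was arbitrary, there is $C'$ with $2b(n)\leq b(2n)+(\log n)^{C'}$ for all large $n$. Iterating, $b(n)\leq hn+\sum_{i\geq0}2^{-i-1}(\log 2^in)^{C'}$.
\end{proof}

When $x$ lies in a proper reductive subgroup, the norms which make up its type can be read off from the product. This rests on the following result on branching.

\begin{fact}[{\cite{MR}}]\label{branching}
Let $F\leq G$ be connected reductive groups over an algebraically closed field of characteristic $0$, with maximal tori $T_F$ and $T$. Suppose that no nontrivial connected normal subgroup of $G$ is contained in $F$. Consider the pairs $(\lambda,\mu)$ such that the irreducible $F$-module of highest weight $\mu$ occurs in the irreducible $G$-module of highest weight $\lambda$. These pairs span $(X^*(T)\oplus X^*(T_F))\otimes\Q$.
\end{fact}

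\begin{prop}\label{poincare}
Suppose that the Zariski closure $G$ of $\Gamma$ is connected and almost simple. Let $F$ be a proper algebraic subgroup of $G$ with reductive identity component. Then $\sum_{\gamma\in F\cap\Gamma}e^{-h|\gamma|}<\infty$.
\end{prop}
\begin{proof}
We may assume that $F$ is connected. Suppose that the series diverges, and let $q=\nu$. Choose a finite set $X_\nu\sub F\cap\Gamma$ and $h'=h'_\nu\in(h,h+1)$ such that
$$Z:=\sum_{\gamma\in X_\nu}e^{-h'|\gamma|}\geq\exp(e^\nu).$$
Let $x,g,w$ be independent. We take $x\in X_\nu$ and $w\in\Gamma$ with laws proportional to $e^{-h'|\cdot|}$, and $g$ generic in $G$ as in Remark \ref{exists}.

Choose finitely many spanning pairs $(\lambda_i,\mu_i)$ as in Fact \ref{branching}, with $\lambda_1$ regular. Let $\rho_i$ have highest weight $\lambda_i$, and let $\pi_i$ be an $F$-equivariant projection onto an irreducible submodule of highest weight $\mu_i$. Call a place \emph{good} if the conclusion of Lemma \ref{transversal} holds for every $\rho_i$, with $Y'=\rho_i(w)$ and with both $Y=\rho_i(x)$ and $Y=\pi_i\rho_i(x)$.

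Take a sequence of triples and of good places $v$, and put $z=xgw$. For the valuation of $\OO_v$ we have $\|\rho_i(z)\|=\|\rho_i(x)\|\,\|\rho_i(gw)\|$, because $g\in G(\kk)$. Moreover
$$\frac{\|\pi_i\rho_i(z)\|}{\|\rho_i(z)\|}=\frac{\|\pi_i\rho_i(x)\|}{\|\rho_i(x)\|}=\frac{|\mu_i(c_F)|}{|\lambda_i(c)|},$$
where $c_F$ and $c$ are given by Lemma \ref{valued}\,(1) for $x$, in $F$ and in $G$ respectively. Since the pairs span, $z$ determines all the $|\lambda_i(c)|=\|\rho_i(x)\|$. By Lemma \ref{valued}\,(2), $z$ determines $xG(\OO_v)$.

By Remark \ref{unif} there is therefore $C$ with the following property. If $xgw=x'g'w'$ and an admissible place $v$ is good for both triples, then $\|x^{-1}x'\|_v\leq\exp(q^C)$. We now choose $N$ and define $J$ as in Proposition \ref{decode}, taking $J$ alone as the type. We get an event of probability at least $1/2$ on which each $z$ is compatible with at most $\exp(q^{O(1)})$ values of $x$.

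Finally, $z$, $x$ and $g$ determine $w$, and $e^{-h'|x|-h'|w|}\leq e^{h'q}e^{-h'|z|}$. Summing over $z$ and $g$, the probability of this event is at most $e^{h'q}\exp(q^{O(1)})/Z$. This tends to $0$, a contradiction.
\end{proof}

\section{An entropy inequality for balls}

In this section $\Gamma$ has no nontrivial unipotent elements. We show that a word of almost maximal entropy supplies its own generic elements. At a suitable pair of scales, a long block lies in a coset of an algebraic group, and the short block which follows it is generic in a coset of the same group. Proposition \ref{decode} then recovers the long block.

\begin{thm}\label{entropy}
For every $\eps>0$ there are $\delta>0$ and $n_0$ with the following property. Let $n\geq n_0$, and let $x\in B_n$ and $w\in\Gamma$ be random elements with finitely many values. If $\Ent(x\mid w)\geq(h-\delta)n$, then $\Ent(x\mid xw)\leq\eps n$.
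\end{thm}
\begin{proof}
Suppose that this fails for $\eps$. Fix $\eta>0$, small in terms of $\eps$, $\sigma$ and $d$, and an integer $r>1+d^2/\eta$. Put $L_i=2^{\nu^i}$ for $1\leq i\leq r$. For each $\nu$ choose a counterexample with $\delta L_r\leq\frac12$ and $\sigma L_r^2\leq n/2$. By Lemma \ref{blocks}, for all $L\leq L_r$,
\begin{equation}\label{two}
\Ent(y_L\mid z_{p+L})\geq hL-1,\qquad\Ent(y_L\mid z_p)\geq\eps L-1.
\end{equation}

A \emph{splitting} is one of the pairs $(L_{i+1}-L_i,L_i)$ or $(L_{i+1}-2L_i,L_i)$, with $i<r$. For a splitting $(l,l')$ we put
$$a=y_l,\qquad b=y_l^{-1}y_{l+l'},\qquad w'=z_{p+l+l'},$$
so that $z_p=abw'$. The law of $b$ is that of $y_{l'}$, up to $o(1)$ in total variation. By \eqref{two}, $\Ent(a,b\mid w')\geq h(l+l')-1$. So by \eqref{E1} and Corollary \ref{growth} there is $C_0$ such that
\begin{equation}\label{indep}
\PP\big((a,b)\in Z_{w'}\big)\leq\nu^{C_0}/\tau
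\end{equation}
whenever the sets $Z_{w'}$ have density at most $e^{-\tau}$ in $B_l\times B_{l'}$.

\emph{Step 1: choice of subvarieties.} Let $l$ be one of the finitely many sequences of lengths which occur as an entry or as the sum of a splitting. Consider sequences of maps $V$ assigning to each $y\in B_l$ a subvariety $V(y)\ni y$, of bounded degree, with at most $\exp(\nu^{O(1)})$ different values. Among them choose one for which
$$D(l):=\lim\mathbb E\dim V(y_l)$$
is within $\eta$ of the infimum. We use the letter $V$ for all the lengths. Let $\exp(\nu^{C_1})$ bound the numbers of values, and put $\tau=\nu^{C_0+C_1+1}$.

Fix $\Delta$. Suppose that a polynomial $P$ of degree at most $\Delta$ is nonzero on a value $W$, but vanishes at $e^{-\tau}|B_l|$ or more points $y$ with $V(y)=W$. Remove those points, and repeat with the remaining ones. The process stops after at most $e^\tau$ steps. Assign to each removed point a component of $W\cap\{P=0\}$ containing it. This gives another sequence of maps of the allowed kind, with smaller dimension at the removed points. Hence $y_l$ is removed with limit probability at most $\eta$.

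We may therefore let $\Delta=\Delta_\nu$ tend to infinity so slowly that the probability of removal is at most $2\eta$ for each length. Call the remaining points \emph{typical}. By construction:
\begin{itemize}
\item[$(*)$] a polynomial of degree at most $\Delta$ which is nonzero on $W$ vanishes at fewer than $e^{-\tau}|B_l|$ typical points $y$ with $V(y)=W$.
\end{itemize}

\emph{Step 2: for each splitting, with probability at least $1-5\eta$, both $a$ and $b$ are typical and $V(a)V(b)\sub V(ab)$.} Let $W_1,W_2,W_3$ be values with $W_1W_2\not\sub W_3$. Choose $P$ of bounded degree vanishing on $W_3$, and $b_0\in W_2$, such that $a\mapsto P(ab_0)$ is nonzero on $W_1$. Whenever $P(ab_0)\neq0$, the polynomial $b\mapsto P(ab)$ is nonzero on $W_2$. By $(*)$, the typical pairs with $V(a)=W_1$, $V(b)=W_2$ and $ab\in W_3$ have density at most $2e^{-\tau}$. There are at most $\exp(3\nu^{C_1})$ triples of values. By \eqref{indep}, all these pairs together have probability $o(1)$.

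\emph{Step 3: choice of scales.} There is $i<r$ with $D(L_{i+1})\leq D(L_i)+\eta$. Put $k=L_i$ and $m=L_{i+1}-L_i$, and note that $k^C=o(m)$ for every $C$. Step 2 for the splitting $(m-k,k)$ gives $D(m)\geq D(k)-5\eta d^2$.

From now on we use the splitting $(m,k)$. The integer
$$2\dim V(ab)-\dim V(a)-\dim V(b)$$
has limit expectation at most $2\eta+5\eta d^2$. It is at least $-2d^2$, and it is nonnegative on the event of Step 2. Let $E$ be the event that $a$ and $b$ are typical, that $V(a)V(b)\sub V(ab)$, and that the three dimensions are equal. Then $\PP(E)\geq1-O(d^2\eta)$, which is at least $1-\eps/(4\sigma)$ by the choice of $\eta$.

On $E$ the subvarieties $a^{-1}V(a)$ and $V(b)b^{-1}$ contain $1$, and their product lies in $a^{-1}V(ab)b^{-1}$. By dimension the three coincide. They thus form a closed irreducible submonoid of $\SL_d$, which is a connected algebraic subgroup.

\emph{Step 4: conditioning.} Let $\theta=(V(a),V(b))$ on $E$, and $\theta=\ast$ elsewhere. Then $\Ent(\theta)=o(m)$ and $\Ent(b)=o(m)$, so \eqref{two} gives $\Ent(a\mid z_p,\theta)\geq\eps m-o(m)$. Every conditional entropy of $a$ is at most $\sigma m$. Hence the values $\theta_0\neq\ast$ with
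\begin{equation}\label{large}
\Ent(a\mid z_p,\ \theta=\theta_0)\geq\eps m/4
\end{equation}
have total probability at least $\eps/(3\sigma)$.

For each value of $(\theta,a,w')$ with $\theta\neq\ast$, choose a polynomial of degree at most $\Delta$, nonzero on $V(b)$, whose conditional probability of vanishing at $b$ is largest. Let $E'\sub E$ be the event that the chosen polynomial vanishes at $b$. By $(*)$, for each $w'$ the pairs $(a,b)$ occurring in $E'$ have density at most $\exp(2\nu^{C_1}-\tau)$. So $\PP(E')\to0$ by \eqref{indep}. We can therefore choose $\theta_0\neq\ast$ satisfying \eqref{large} and $\PP(E'\mid\theta=\theta_0)\to0$. We condition on $\theta=\theta_0$.

\emph{Step 5: conclusion.} Let $(a_0,b_0)$ be a value of $(a,b)$, and let $H_\nu=a_0^{-1}V(a_0)=V(b_0)b_0^{-1}$ be the group of Step 3. Fix representatives for the right cosets of $H_\nu\cap\Gamma$ in $\Gamma$, and write
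$$\tilde x=a_0^{-1}a,\qquad g=bb_0^{-1},\qquad b_0w'=\tilde w\,t,$$
where $\tilde w\in H_\nu\cap\Gamma$ and $t$ is a representative. Then $\tilde x\in H_\nu\cap B_{2m}$, $g\in H_\nu\cap B_{2k}$, and $z_p=a_0\,\tilde xg\tilde w\,t$. In particular $z_p$ determines $t$, and so it determines $\tilde xg\tilde w$.

By Step 4, $g$ is generic over $(\tilde x,\tilde w)$ for the scale $q=2k$, and $2m\leq e^q$. Proposition \ref{decode} gives
$$\Ent(\tilde xg\mid z_p)\leq\log2+q^{O(1)}+o(1)\,\sigma(2m+2k)=o(m).$$
Since $\Ent(g)=o(m)$, this contradicts \eqref{large}.
\end{proof}

\begin{cor}\label{stat}
Let $\Gamma$ be a finitely generated linear group in characteristic $0$ which has no nontrivial unipotent elements and is not virtually abelian. Fix any finite generating set, and let $x,y$ be independent and uniform on the sphere $\Sigma_n$ of radius $n$. For every $\eps>0$ there is $\delta>0$ such that, for large $n$,
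$$\PP\big(|x^{-1}y|\leq(2-\eps)n\big)\leq e^{-\delta n}.$$
In particular $\Gamma$ is statistically hyperbolic. This applies to every finitely generated subgroup of a compact Lie group which is not virtually abelian.
\end{cor}
\begin{proof}
A virtually solvable linear group without nontrivial unipotents is virtually abelian, by the Lie--Kolchin theorem. So $h>0$ by the Tits alternative, and $|\Sigma_n|\geq e^{hn}$ by submultiplicativity. We may assume $\eps<1$. Take $\delta\leq\eps h/3$ given by Theorem \ref{entropy} for $\eps h/3$.

Suppose that the event has probability greater than $e^{-\delta n}$, and condition on it. Then $\Ent(x,y)\geq2\log|\Sigma_n|-\delta n$, so $\Ent(x^{-1}\mid y)\geq(h-\delta)n$. By the theorem,
$$\Ent(x^{-1}y)=\Ent(x,y)-\Ent(x^{-1}\mid x^{-1}y)\geq(2-2\eps/3)hn.$$
But $\Ent(x^{-1}y)\leq(2-\eps)hn+o(n)$, which is impossible for large $n$.
\end{proof}

\section{Generic elements}

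We now suppose that the Zariski closure $G$ of $\Gamma$ is connected, absolutely almost simple and \emph{anisotropic} over $K$. In characteristic $0$ the last condition means that $G(K)$ has no nontrivial unipotent elements. It implies that the elements of $G(K)$ are semisimple and that every $K$-subgroup of $G$ has reductive identity component. These hypotheses hold when $\Gamma$ is dense in a compact connected simple Lie group. They imply $h>0$ by the Tits alternative.

The group $G$ acts on the subspaces of its Lie algebra $\g$, taken over $\Kb$, by the adjoint representation. By Selberg's lemma the finite subgroups of $\Gamma$ have order at most some constant $b_\Gamma$. We first show that words of almost maximal entropy move every subspace in many ways, and then reduce the case of a subvariety to this one.

\begin{prop}\label{subspace}
There is no sequence of integers $n\to\infty$, random elements $x\in B_n$ and subspaces $0\neq\ff\subsetneq\g$ such that $\Ent(x\mid x\ff)\geq hn-o(n)$.
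\end{prop}
\begin{proof}
Suppose there is one, and let $z_i=x_{i+1}\cdots x_n$. Apply Lemma \ref{blocks} with $w=\ff$. For each fixed $L$, as $\nu\to\infty$,
\begin{equation}\label{both}
\Ent(y_L\mid z_{p+L}\ff)\geq hL-o(1),\qquad\Ent(y_L\mid z_p\ff)\geq hL-o(1).
\end{equation}

\emph{Case 1: there are proper subvarieties $Z_\nu$ of $G$, of bounded degree, with $\beta:=\lim\PP(z_p\in Z_\nu)>0$.} Choose them of least dimension, and put
$$\Lambda:=\{\gamma\in\Gamma:\gamma Z_\nu=Z_\nu\text{ for almost all }\nu\}.$$
This group stabilises the ultraproduct of the $Z_\nu$, a nonempty proper closed subset of $G(\Omega)$. So its Zariski closure is a proper $K$-subgroup of $G$. By Proposition \ref{poincare} we can fix $L$ with
$$\sum_{l\geq L}|\Lambda\cap B_l|\,e^{-hl}\leq e^{-1}.$$

Fix a large integer $T$. For $\gamma\in B_T\setminus\Lambda$, the set $Z_\nu\cap\gamma Z_\nu$ has bounded degree and smaller dimension. By minimality, it contains one of $z_p,\dots,z_{p+T}$ with probability $o(1)$. Thus, outside an event of probability $o(1)$, any two of these tails which lie in $Z_\nu$ differ on the left by an element of $\Lambda$. Moreover, at least $\beta T/2$ of them lie in $Z_\nu$ with probability at least $\beta/2-o(1)$.

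Put $r=\lfloor\beta T/(2L)\rfloor-1$. Then, with probability at least $\beta/3$, the block $y_T$ lies in
$$Y:=\bigcup B_{l_0}(\Lambda\cap B_{l_1})\cdots(\Lambda\cap B_{l_r})B_{l_{r+1}},$$
where the union is over $l_0+\dots+l_{r+1}=T$ with $l_1,\dots,l_r\geq L$. By the choice of $L$,
$$|Y|\leq e^{hT-r}\Big(\sum_{l\leq T}|B_l|e^{-hl}\Big)^2=e^{hT-r+o(T)}.$$
By \eqref{E1}, $\lim\Ent(y_T)\leq hT-\beta r/3+o(T)$. For large $T$ this contradicts \eqref{both}.

\emph{Case 2: there are no such subvarieties.} Fix a large $L$, and put $y=y_L$ and $m=\dim G$. Let $g_1,\dots,g_m$ be conditionally independent copies of $z_{p+L}$ given $y$, and put $u=(g_1\ff,\dots,g_m\ff)$.

We claim that the stabiliser of $u$ in $G$ is finite with probability tending to $1$. For $0\neq A\in\g$, the set of $g\in G$ with $[A,g\ff]\sub g\ff$ is closed and defined by polynomials of bounded degree. It is proper: otherwise the intersection of the conjugates of the normaliser of $\ff$ would be a nonzero ideal of $\g$, and $\ff$ would be an ideal. Since $y$ has at most $|B_L|$ values, $g_i$ avoids such a set with probability tending to $1$, even if $A$ depends on $y,g_1,\dots,g_{i-1}$. So each new coordinate lowers the dimension of the stabiliser until it is $0$, which proves the claim.

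Fix a representative of each $\Gamma$-orbit of tuples. Write $u=wu_0$, where $u_0$ is a representative and $w\in\Gamma$ is a function of $u$. Put $\omega_L=\log|B_L|-hL$, so that $\omega_L/L\to0$. By \eqref{both} and \eqref{E2}, both $\Inf(y;u)$ and $\Inf(y;yu)$ are at most $m\omega_L+o(1)$. Hence, for almost all $\nu$,
$$\Ent(y\mid w)\geq hL-m\omega_L-1,\qquad\Ent(y\mid yu)\geq hL-m\omega_L-1.$$
The tuple $yu=ywu_0$ determines $u_0$. It leaves at most $b_\Gamma$ possibilities for $yw$ when the stabiliser is finite, and at most $|B_L|$ in any case. Therefore
$$\Ent(y\mid yw)\geq\Ent(y\mid yu)-\Ent(yw\mid yu)\geq hL-m\omega_L-\log b_\Gamma-2.$$
For large $L$ this contradicts Theorem \ref{entropy} with $\eps=h/2$.
\end{proof}

\begin{thm}\label{main}
Let $G\leq\SL_d$ be a connected, absolutely almost simple, anisotropic group over a field of characteristic $0$. Let $\Gamma$ be a Zariski dense group of rational points of $G$, with any finite generating set. Then there are $C,c>0$ such that, for every $n$ and every polynomial $P$ which does not vanish identically on $G$,
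$$|\{\gamma\in B_n:P(\gamma)=0\}|\leq C\deg(P)\,e^{-cn}\,|B_n|.$$
\end{thm}
\begin{proof}
We may take $K$ to be the field generated by the entries of $\Gamma$. Call $j$ \emph{small} if there is $c>0$ such that, for large $n$, every subvariety $V\sub G$ of dimension at most $j$ and degree at most $e^{cn}$ satisfies $|V\cap B_n|\leq e^{(h-c)n}$. It suffices to show that $\dim G-1$ is small. Indeed, B\'ezout's inequality then gives the result when $\deg(P)\deg(G)\leq e^{cn}$, and otherwise the bound is trivial.

Since $h>0$, the integer $0$ is small. Suppose that $j<\dim G$ is the least integer which is not small. Then there are sequences $n\to\infty$ and $V$ with
$$\dim V=j,\qquad\log\deg V=o(n),\qquad\log|V\cap B_n|\geq hn-o(n).$$
Write a uniform element of $V\cap B_n$ as $ax$, where $a\in B_{\lceil n/2\rceil}$ and $x\in B_{\lfloor n/2\rfloor}$ are functions of that element. Then $\Ent(a)$ and $\Ent(x)$ are $hn/2+o(n)$, and $\Inf(a;x)=o(n)$.

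Put $\theta=Vx^{-1}$. We claim that $\Ent(\theta)=o(n)$. Let $x'$ be a conditionally independent copy of $x$ given $a$, and put $\theta'=Vx'^{-1}$. By \eqref{E2}, $\Ent(a\mid x,x')\geq hn/2-o(n)$. We always have $a\in\theta\cap\theta'$. If $\theta\neq\theta'$, this intersection has $e^{o(n)}$ components, of degree $e^{o(n)}$ and of dimension less than $j$. As $j-1$ is small, it then contains at most $e^{(h-c)n/2+o(n)}$ points of $B_{\lceil n/2\rceil}$, for a fixed $c>0$. Hence $\PP(\theta\neq\theta')\to0$. By Fano's inequality,
$$\Ent(\theta\mid a)=\Ent(\theta\mid a,\theta')\leq\Ent(\theta\mid\theta')=o(n),$$
and so $\Ent(\theta)\leq\Inf(a;x)+o(n)=o(n)$, as claimed.

Let $F=\{g\in G:Vg=V\}$, a proper algebraic subgroup of $G$. The variable $\theta$ determines the coset $xF$. If $F$ were finite, $\theta$ would leave at most $b_\Gamma$ possibilities for $x$, which is absurd. So $\ff:=\mathrm{Lie}(F)$ is a nonzero proper subspace of $\g$, and $x\ff$ is a function of $\theta$. Thus $\Ent(x\mid x\ff)\geq hn/2-o(n)$, contrary to Proposition \ref{subspace}.
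\end{proof}

The Cartan subgroups of $G$ are its maximal tori. An element which generates a dense subgroup of one of them is regular, and that torus is the only Cartan subgroup containing it. This condition is not Zariski open, but the dependence on the degree in Theorem \ref{main} allows us to treat it.

\begin{cor}\label{cartan}
Under the hypotheses of Theorem \ref{main}, outside an exponentially small proportion,

$(1)$ the elements of $B_n$ generate Zariski dense subgroups of Cartan subgroups of $G$, and

$(2)$ the pairs in $B_n\times B_n$ generate Zariski dense subgroups of $G$.

\noindent For a dense subgroup of a compact connected simple Lie group, both statements hold for the usual topology.
\end{cor}
\begin{proof}
(1) We bound multiplicative relations by the standard argument of \cite{LP}. Let $\mathcal U$ be the set of $\alpha\in\Kb^\times$ of degree at most $d!\,[K:K_0]$ over $K_0$ such that $\alpha^{\pm1}$ are integral over $R$. Fix $N$, and one place above each $v\in\Pl\cup[N]^s$. Let $\mathrm{ht}(\alpha)$ be the sum, over these places, of the average of $\big|\log|\alpha'|_v\big|$ over the $K_0$-conjugates $\alpha'$ of $\alpha$. This is a seminorm on $\Kb^\times\otimes\Q$.

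If $\alpha\in\mathcal U$ and $\mathrm{ht}(\alpha)\leq1$, then the coefficients of its minimal polynomial are bounded on $\Pl\cup[N]^s$ independently of $N$. By Lemma \ref{count} we can fix $N$ so that there is only a finite number $n_1$ of such $\alpha$. Considering powers, an element of $\mathcal U$ with $\mathrm{ht}\leq1/n_1$ is a root of unity of order at most $n_1$.

Let $T$ be a maximal torus. Suppose that $\gamma\in B_n$ is conjugate to $t\in T$ and that $\langle t\rangle$ is not dense in $T$. The values $\alpha_1,\dots,\alpha_r$ of the simple roots at $t$ are ratios of eigenvalues of $\gamma$. So they generate a subgroup contained in $\mathcal U$, and $\mathrm{ht}(\alpha_i)=O(n)$. They satisfy a relation $\prod\alpha_i^{m_i}=1$, say with $|m_1|=\max|m_i|>0$.

By Dirichlet's theorem, for each integer $Q\geq2$ there are integers $p_i$ with $1\leq p_1\leq Q^r$ and $|p_1m_i/m_1-p_i|\leq1/Q$. Then $\mathrm{ht}(\prod\alpha_i^{p_i})=O(n/Q)$, which is at most $1/n_1$ for some $Q=O(n)$. Hence $\chi(t)=1$ for a nontrivial character $\chi$ of norm at most $n^{C}$, where the norm is invariant under the Weyl group and $C$ is a constant.

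The product of $\chi-1$ over all these characters is a nonzero Weyl-invariant function on $T$. It extends to $G$ as a linear combination of irreducible characters whose highest weights have norm $n^{O(1)}$. The monoid of dominant weights is finitely generated, so this extension is a polynomial of degree $n^{O(1)}$. It vanishes at $\gamma$, and Theorem \ref{main} applies.

(2) Let $x$ generate a dense subgroup of a maximal torus $T$. If $\langle x,y\rangle$ is not dense, then $y$ stabilises the Lie algebra of its closure. This is one of boundedly many proper $T$-stable subspaces of $\g$ containing $\mathrm{Lie}(T)$. Since the adjoint representation is irreducible, $y$ is a zero of a polynomial of bounded degree which is nonzero on $G$ and depends only on $x$. We conclude by (1) and Theorem \ref{main}.

The last statement holds because closed subgroups of compact linear groups are algebraic.
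\end{proof}

\begin{rem}\label{limits}
Anisotropy is used twice in Theorem \ref{main}. It excludes unipotent elements in Proposition \ref{decode}, and it makes the closure of $\Lambda$ reductive in Proposition \ref{subspace}. For an isotropic group one would also have to control the subgroups of $\Gamma$ contained in proper parabolic subgroups, and the arguments above do not do this.
\end{rem}

\end{document}
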